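# Edge dislocations as ground states of planar particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider identical particles in the plane with an infinite-range pair potential that crystallizes on the triangular lattice. Examples are the Lennard-Jones potentials $r^{-2p}-2r^{-p}$ with $p$ large. We prove that there is an infinite ground state containing one edge dislocation. There is no reference lattice, and competitors may move, add and remove atoms. We also prove that the perfect lattice and the single dislocations with a shortest Burgers vector are the only nonempty ground states with finitely many defects. The core of such a dislocation is bounded, its far field is Volterra's, and its energy up to radius $R$ is $K\log R+\gamma+o(1)$, where $\gamma$ is the minimum of an infinite cell problem.

## 1. Introduction

### 1.1 Previous results

Hudson [H] showed that the energy of a point defect in a one-dimensional chain is given by an infinite cell problem, that this problem has a minimizer, and that the minimizer is localized. The purpose of that programme is to understand the defects which govern the strength of crystals. The most important of these are dislocations, for which the best known results are as follows.

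* Hudson and Ortner [HO1] proved that a globally stable *screw* dislocation exists in a scalar nearest-neighbour model on a fixed lattice. Their periodic potential must satisfy $\psi(t)\ge\frac12\psi''(0)t^2$ on $[-\frac12,\frac12]$. Locally stable configurations in scalar models are constructed in [HO2, ADGP].
* For vectorial models, including edge dislocations, Ehrlacher, Ortner and Shapeev [EOS] developed a regularity and approximation theory; see also [BH]. This theory *assumes* that the dislocation exists.
* For discrete edge dislocations, the leading logarithmic term of the energy was computed by $\Gamma$-convergence in [ADLPP] (linearized) and [ADPP] (nonlinear). These models have a reference lattice and impose separation conditions on the dislocations. In [ADPP], a treatment directly on the deformed configuration is posed as a problem.
* For genuine particle systems, Theil [T] proved crystallization for a class of steep potentials. This concerns the perfect lattice.

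We prove existence, classification and the energy expansion for edge dislocations in a genuine particle system. To my knowledge, none of these was known for any pair potential.

### 1.2 Setting

Let $\Lambda$ be the triangular lattice with unit vectors $a_1,\dots,a_6$. Sums over $\rho$ run over $\Lambda\setminus\{0\}$. Let $V\in C^3(0,\infty)$ satisfy
$$r^2V(r)\to+\infty\ \ (r\to0),\qquad |V^{(k)}(r)|\le Cr^{-5-k}\ \ (r\ge1,\ 0\le k\le3).\tag{V}$$
Write $V(x)=V(|x|)$ for vectors, and put $E_*=\frac12\sum_\rho V(\rho)$.

A *configuration* is a set $X\subset\mathbb R^2$ whose mutual distances have a positive infimum. Set
$$E_x(X)=\tfrac12\sum_{x'\in X\setminus\{x\}}V(x-x')-E_*,\qquad E_X(\psi)=\sum_{x\in X}\psi(x)E_x(X).$$
Fix a smooth, radial, nonincreasing $\varphi$, equal to $1$ on $B_2$ and to $0$ outside $B_3$. Put $\varphi_{z,r}=\varphi((\cdot-z)/r)$ and $\varphi_r=\varphi_{0,r}$.

A *modification* of $X$ (in a ball $B$) is a configuration $X'$ that equals $X$ outside a bounded set (outside $B$). The number
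$$\Delta E(X',X)=\lim_{R\to\infty}\big(E_{X'}(\varphi_R)-E_X(\varphi_R)\big)$$
is the change in pair energy minus $E_*$ times the change in the number of atoms. We call $X$ a **ground state** if $\Delta E(X',X)\ge0$ for every modification.

Two atoms are *neighbours* if their distance is less than $3/2$. If $x$ has exactly six neighbours $x_j$, put
$$e_x=\min\Big\{\tfrac14,\ \min\sum_j|x_j-x-Qa_j|^2\Big\},$$
where the inner minimum is over labellings and $Q\in SO(2)$. Otherwise put $e_x=\frac14$. This is a lower semicontinuous function of the positions. Write $e_X(U)=\sum_{x\in X\cap U}e_x$.

Our only other hypothesis is that $V$ crystallizes nondegenerately: for some $c_0>0$,
$$E_X(1)\ge c_0\,e_X(\mathbb R^2)\quad\text{for every finite }X.\tag{C}$$

Fix a small $\delta=\delta(V)>0$. An atom is a **defect** if $e_x>\delta^2$. We call $X$ *crystalline* in an open set $U$ if no defect lies within distance $10$ of $U$ and $U$ is covered by triangles of mutual neighbours. There is then a locally defined, orientation-preserving *chart* $\xi$, which maps these triangles affinely onto those of $\Lambda$ (§2.2). Put $G=I-\nabla\xi$.

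On going once round an annulus, $\xi$ changes by a symmetry of $\Lambda$. If this symmetry is a translation, then $G$ is single-valued, and the annulus *has Burgers vector* $b=\oint G\,dx\in\Lambda$.

The elastic constants are
$$\mu=\frac1{8\sqrt3}\sum_\rho|\rho|^2V''(|\rho|),\qquad W(F)=\tfrac12\mathbb CF:F=\mu|\operatorname{sym}F|^2+\tfrac\mu2(\operatorname{tr}F)^2,\qquad K=\frac{\mu}{3\pi}.$$
In complex notation, Volterra's displacement is
$$u_b(re^{i\vartheta})=\tfrac1{2\pi}\big(b\vartheta-\tfrac i3b\log r-\tfrac i3\bar b\,e^{2i\vartheta}\big),\qquad G_b=\nabla u_b .$$
Let $\mathcal D$ be the class of configurations that are crystalline outside some ball, with Burgers vector $a_1$ and with $G-G_{a_1}\in L^2$ there. On $\mathcal D$ define
$$\mathcal E(X)=\liminf_{R\to\infty}\big(E_X(\varphi_R)-K\log R\big).$$

### 1.3 Results

Theorems 1–3 assume (V) and (C).

**Theorem 1 (existence).** The class $\mathcal D$ contains a ground state.

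**Theorem 2 (classification).** For a nonempty ground state $X$ the following are equivalent.

1. $X$ has finitely many defects.
2. $\liminf_{R\to\infty}e_X(B_R)/\log R<\infty$.
3. After a rigid motion, either $X=\Lambda$ or $X\in\mathcal D$.

In that case all defects lie in one ball whose radius depends only on $V$.

In particular, no such ground state has a longer Burgers vector (Frank's rule), or a nonempty defect cluster with Burgers vector zero.

Let $Z=\{x:|x|\ge r_0,\ x-u_{a_1}(x)\in\Lambda\}$ be the unrelaxed dislocation, where $r_0$ is a large constant.

**Theorem 3 (core energy).** The number $\gamma=\inf_{\mathcal D}\mathcal E$ is finite. It is attained exactly at the ground states in $\mathcal D$, and each of them satisfies $E_X(\varphi_R)=K\log R+\gamma+o(1)$. Moreover,
$$E_Z(\varphi_N)+\inf\{\Delta E(X,Z):X=Z\text{ outside }B_N\}=K\log N+\gamma+o(1).$$

**Proposition 4.** For all sufficiently large $p$, the potential $r^{-2p}-2r^{-p}$ satisfies (V) and (C) after a change of the units of length and energy.

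The theorems are therefore unconditional for these potentials, and for the larger class in §7. I do not prove (C) for $p=6$, so for that exponent they are conditional. Uniqueness of the core is not claimed.

### 1.4 Method and conventions

The difficulty is that nothing is known about the core of a minimizer. It could contain voids, cracks, rotated grains or many dipoles. We never examine it. Instead, we show that a minimizer with logarithmic energy at scale $R$ has, near any defect, a single cluster of defects of size at most $R^{1/4}$. At scale $R^{1/2}$ it satisfies the same hypothesis with a universal constant. Iteration bounds the core.

The clearing-out and covering arguments are modelled on Ginzburg–Landau theory [BBH, St], where the analogue of Theorem 2 is due to Shafrir, Sandier and Mironescu [Sh, Sa, M]. Local lattice charts, and the idea of §7, come from [T]. We use the following theorem as a black box.

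**Geometric rigidity** ([FJM] for $q=2$, [CS] for $1<q<\infty$). On a bounded Lipschitz domain, every $y\in W^{1,q}$ admits $Q\in SO(2)$ with $\|\nabla y-Q\|_q\le C\|\operatorname{dist}(\nabla y,SO(2))\|_q$. The constant is invariant under scaling.

Constants in $\lesssim$ depend only on $V$ unless stated otherwise. We choose small constants $\delta,\delta_1,\eta$ in this order, and then a large $r_0$. Radii called $r$ in §§2–6 are at least $r_0$. Lattice functions are identified with their piecewise affine interpolants, and $D_\rho v=v(\cdot+\rho)-v$. Summing along lattice paths gives $\|D_\rho v\|_q\lesssim|\rho|\,\|\nabla v\|_q$.

## 2. Preliminaries

### 2.1 Consequences of the hypotheses

Define the Hessian of the lattice by
$$H(u,v)=\tfrac12\sum_{\lambda\in\Lambda}\sum_\rho\nabla^2V(\rho)[D_\rho u(\lambda),D_\rho v(\lambda)].$$

**Lemma 2.1.**

(a) We have $\sum_\rho\nabla V(\rho)\otimes\rho=0$, $\mu>0$, and $\frac14\sum_\rho\nabla^2V(\rho)[F\rho,F\rho]=\frac{\sqrt3}2W(F)$.

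(b) Every modification $Y$ of $\Lambda$ satisfies $\Delta E(Y,\Lambda)\ge c_0e_Y(\mathbb R^2)$.

(c) For finitely supported $v$, $H(v,v)\gtrsim\|\nabla v\|_2^2$.

(d) There is $d_0\in(0,\frac12]$ such that every ground state is $d_0$-separated. Ground states also satisfy $e_X(B(z,R))\lesssim R$ for $R\ge1$.

*Proof.* (a) Apply (C) to large discs of $(1+t)\Lambda$. The energy per atom is $\gtrsim t^2$ for small $t$ and vanishes at $t=0$. Hence $\sum|\rho|V'(|\rho|)=0$ and $\mu>0$. The two identities follow because sixfold symmetric tensors of order two and four are isotropic.

(b) Repeat the modification periodically with period lattice $L\Lambda$, $L\in\mathbb N$. Apply (C) to discs whose radius tends to infinity, and then let $L\to\infty$.

(c) Apply (b) to $(\mathrm{id}+tv)(\Lambda)$ and let $t\to0$. This gives $H(v,v)\gtrsim\sum_{\lambda,j}(a_j\cdot D_{a_j}v)^2\gtrsim\|\operatorname{sym}\nabla v\|_2^2$. Now use Korn's inequality.

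(d) Let $d<1$ be the infimum of the distances, and let $x$ have another atom within $2d$. Deleting $x$ lowers the energy by at least $\inf_{r\le2d}V(r)-Cd^{-2}$. By (V), this exceeds $2$ when $d<d_0$.

For the second claim, delete $X_0=X\cap B(z,R+2)$. Its interaction with the remaining atoms is $O(R)$, so $E_{X_0}(1)\lesssim R$. Now use (C). ∎

In §§2–5 all configurations are $d_0$-separated, apart from arbitrary competitors. Thus
$$\sum_{x'\in X,\ |x'-x|\ge r}|\nabla^kV(x-x')|\lesssim r^{-3-k}.\tag{2.1}$$

### 2.2 Charts

This subsection needs only that $\delta$ is below an absolute constant. In particular, it remains valid with $2\delta^2$ in place of $\delta^2$.

Let $U$ be open and connected, with no defect within distance $10$. Each atom near $U$ is a vertex of six almost equilateral triangles of mutual neighbours, which form its *star*. If two such triangles intersect, they have vertices within distance $2/\sqrt3+O(\delta)<3/2$. Both then lie in the stars of two neighbouring atoms, so they meet in a common face. The union of the triangles is therefore relatively open and closed in $U$. Hence:

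> Either $X$ is crystalline in $U$, or $U$ contains no atoms.

In the first case, each star maps simplicially onto a star of $\Lambda$, preserving orientation. This map is unique up to an orientation-preserving symmetry of $\Lambda$. Continuation along paths defines the chart $\xi$ on the universal cover of $U$. The strain
$$S=\tfrac12(I-\nabla\xi^T\nabla\xi)=\operatorname{sym}G-\tfrac12G^TG$$
does not depend on the branch, and $|S|$ is comparable to $\operatorname{dist}(\nabla\xi,SO(2))$. Since a star is determined by its edge lengths, $e_x$ is comparable to the integral of $|S|^2$ over the star of $x$.

Suppose $U=B(z,R)$, and normalize $|\xi(z)|\le1$. The map $\xi$ is locally $(1+C\delta)$-bi-Lipschitz. Lifting segments gives an inverse $y$ on $B_{0.9R}$ whose image contains $B(z,0.8R)$. Both maps are $(1+C\delta)$-Lipschitz, since their domains are convex. The atoms in the image of $y$ are exactly the points $y(\lambda)$, $\lambda\in\Lambda$.

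Conversely, let $\zeta:U\to\mathbb R^2/\Lambda$ be locally Lipschitz with $|\nabla\zeta-I|\le g\ll\delta$. Away from $\partial U$, its zero set is $\frac12$-separated and crystalline, with $e_x\lesssim g^2$. Its chart is the affine interpolant of a lift of $\zeta$. So on every triangle $T$, and for every matrix $F$,
$$|\nabla\xi-F|\lesssim\operatorname{ess\,sup}_T|\nabla\zeta-F|.\tag{2.2}$$

**Lemma 2.2.** Let $X$ be crystalline in the annuli $A_k=\{2^kr<|x|<2^{k+2}r\}$, $0\le k\le n$. Suppose $\Theta_k:=\int_{A_k}|S|^2\le c(2^kr)^2$, where $c$ is a small absolute constant. Then the annuli have a Burgers vector, and after rotating $X$,
$$\|G\|_{L^2(A_k)}\lesssim\sum_{j=k}^n2^{k-j}\Theta_j^{1/2}.$$
In particular, $\sum_k\|G\|_{L^2(A_k)}^2\lesssim\sum_k\Theta_k$. We may take $n=\infty$ if the series converges.

*Proof.* Apply rigidity on overlapping sectors of $A_k$, going once round. Successive rotations differ by $O(\Theta_k^{1/2}/(2^kr))$. The rotational part of the monodromy is therefore small. Its angle is a multiple of $\pi/3$, so it is trivial.

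We obtain rotations $Q_k$ with $\|\nabla\xi-Q_k\|_{L^2(A_k)}\lesssim\Theta_k^{1/2}$. Comparing on overlaps gives $2^kr|Q_k-Q_{k+1}|\lesssim\Theta_k^{1/2}+\Theta_{k+1}^{1/2}$. Rotate so that $Q_n=I$, or $\lim Q_k=I$, and sum. ∎

### 2.3 The Volterra field

Direct computation gives $\oint G_b\,dx=b$ and $\operatorname{div}\mathbb CG_b=0$. The resultant of the traction $\mathbb CG_b\nu$ on circles about $0$ vanishes. Also
$$W(G_b)=\frac{\mu|b|^2(1+\cos^2\vartheta)}{9\pi^2|x|^2},$$
where $\vartheta$ is now the angle between $x$ and $b$.

If an annulus has Burgers vector $b$, then $G=G_b+\nabla v$ with $v$ single-valued. Let $s<t$, and let $\chi=\varphi_t-\varphi_s$ be supported in the annulus. Integration by parts gives
$$\int\chi W(G)=K|b|^2\log\frac ts+\int\chi W(G-G_b)+J_t-J_s,\tag{2.3}$$
where $J_t=-\int v\cdot(\mathbb CG_b)\nabla\varphi_t$. Since the resultant vanishes, we may subtract a constant from $v$ in $J_t$. Poincaré's inequality then gives
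$$|J_t|\lesssim|b|\,\|G-G_b\|_{L^2(2t<|x|<3t)}.\tag{2.4}$$

## 3. Regions without defects

A function $\psi$ is *adapted* to $B(z,r)$ if it is supported there and $|\nabla^k\psi|\lesssim r^{-k}$ for $k\le3$. To apply the next two lemmas to cutoffs on annuli or perforated discs, we split the cutoffs into adapted functions by a partition of unity. The radius of each piece is a small fixed multiple of its distance to the boundary of the region where the hypotheses hold.

**Lemma 3.1 (Cauchy–Born estimate).** Let $X$ be crystalline in $B=B(z,10r)$, with $g=\sup_B|G|\le1/100$. Put $m=\int_B|G|^2$. Put $\omega^2=\sum|G_T-G_{T'}|^2$, summed over adjacent triangles in $B$. If $\psi$ is adapted to $B(z,r)$, then
$$\Big|E_X(\psi)-\int\psi W(G)\Big|\lesssim gm+\omega\sqrt m+\frac{1+m}r.$$
In particular, $|E_X(\psi)|\lesssim m+1/r$.

*Proof.* Put $u=y-\mathrm{id}$, and let $c$ be its mean on $B_{4r}$. Then $\|u-c\|_{L^2(B_{4r})}\lesssim r\sqrt m$. By (2.1), up to an error $O(1/r)$,
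$$E_X(\psi)=\tfrac12\sum_\lambda\psi(y(\lambda))\sum_{|\rho|\le r}\big(V(\rho+D_\rho u(\lambda))-V(\rho)\big).$$
Let $F(\lambda)$ be $\nabla u$ on a lattice triangle in a fixed position relative to the vertex $\lambda$. On $\Lambda\cap B_{2r}$ we have
$$|D_\rho u|\le2g|\rho|,\qquad\|D_\rho u\|_2\lesssim|\rho|\sqrt m,\qquad\|D_\rho u-F\rho\|_2\lesssim|\rho|^2\omega.$$

Expand $V$ to second order. The cubic remainder is $O(gm)$. By Lemma 2.1(a), the quadratic term is
$$\tfrac{\sqrt3}2\sum_\lambda\psi(y(\lambda))W(F(\lambda))+O(\omega\sqrt m+r^{-3}m).$$
We have $\nabla u=G\circ y+O(|G\circ y|^2)$ and $\det\nabla y=1+O(g)$. So the quadratic term equals $\int\psi W(G)+O(gm+\omega\sqrt m+m/r)$.

The linear term is $\sum_\lambda\psi(y(\lambda))L(\lambda)$, where $L=\frac12\sum_{|\rho|\le r}\nabla V(\rho)\cdot D_\rho u$. Lemma 2.1(a) gives $\|L\|_2\lesssim\omega+r^{-3}\sqrt m$. Replacing $\psi(y(\lambda))$ by $\psi(\lambda+c)$ therefore costs at most
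$$Cr^{-1}\|u-c\|_2\|L\|_2\lesssim\omega\sqrt m+r^{-3}m.$$
After this replacement, summation by parts gives
$$\tfrac12\sum_\lambda(u(\lambda)-c)\cdot\sum_{|\rho|\le r}\nabla V(\rho)\big(\psi(\lambda+c-\rho)-\psi(\lambda+c)\big).$$
Expand $\psi$ in the inner sum. The first-order term is $O(r^{-4})$ by Lemma 2.1(a). The second-order term vanishes because $\nabla V$ is odd. The remainder is $O(r^{-3})$. Since $\sum_\lambda|u-c|\lesssim r^2\sqrt m$, the total is $O(\sqrt m/r)$.

The last assertion follows from $\omega\lesssim\sqrt m$. ∎

We say that $X$ is *in equilibrium* in $U$ if the force on every atom in $U$ vanishes. Put $\Theta(z,r)=\int_{B(z,r)}|S|^2$.

**Lemma 3.2 (regularity).** For sufficiently small $\delta$, the following hold.

(a) If $X$ is crystalline and in equilibrium in $B(z,r)$, then
$$\Theta(z,s)\lesssim(s/r)^{3/2}\Theta(z,r)+s^{-4}\qquad(r_0\le s\le r).$$

(b) Let $X$ be crystalline and in equilibrium in $B(z,10^3r)$, with $\int_{B(z,10^3r)}|G|^2\le m\le C_1r$. Then $|G|\lesssim r^{-1/6}$ on $B(z,200r)$. For $\psi$ adapted to $B(z,r)$,
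$$\Big|E_X(\psi)-\int\psi W(G)\Big|+\Big|E_X(\psi)-\int\psi W(S)\Big|\lesssim r^{-1/6}(1+m).$$
The constants here may depend on $C_1$.

(c) Consider a sequence as in (b), with $r\to\infty$, $m\ge1$ and $C_1$ fixed. The fields $rm^{-1/2}G(z+r\,\cdot)$ are precompact in $L^2(B_1)$. Every limit $G_\infty$ is curl-free and satisfies $\operatorname{div}\mathbb CG_\infty=0$.

*Proof. Step 1: harmonic approximation.* Let $X$ be crystalline and in equilibrium in $B(z,10r)$. Put $u=y-\mathrm{id}$; norms of $u$ are taken over $B_{9r}$. Cut off $u$ minus its mean to obtain a finitely supported $\tilde u$, with $\nabla\tilde u=\nabla u$ on $B_{4r}$ and $\|\nabla\tilde u\|_2\lesssim\|\nabla u\|_2\lesssim r$.

Let $v$ be supported in $B_{2r}$. Equilibrium and (2.1) give
$$\Big|\sum_\lambda\sum_{|\rho|\le r}\nabla V(\rho+D_\rho u)\cdot D_\rho v\Big|\lesssim r^{-4}\|v\|_1\lesssim r^{-2}\|\nabla v\|_2.$$
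Whenever $|\rho+k|\ge|\rho|/2$,
$$|\nabla V(\rho+k)-\nabla V(\rho)-\nabla^2V(\rho)k|\lesssim|\rho|^{-8}|k|^2.$$
This is Taylor's theorem if $|k|\le|\rho|/2$, and otherwise each term separately obeys the bound. It applies to $k=D_\rho u$ because $y$ is bi-Lipschitz. Since $\sum_\lambda D_\rho v=0$, we get
$$|H(\tilde u,v)|\lesssim(\|\nabla u\|_4^2+r^{-2})\|\nabla v\|_2.$$
By Lemma 2.1(c) we may write $\tilde u=h+w$, where $w$ is supported in $B_{2r}$, $H(h,v)=0$ for all $v$ as above, and
$$\|\nabla w\|_2\lesssim\|\nabla u\|_4^2+r^{-2},\qquad\|\nabla h\|_2\lesssim\|\nabla u\|_2.\tag{3.1}$$

Let $f=D_{a_j}h$. Let $\chi$ be a cutoff between $B_r$ and $B_{3r/2}$. Then $H(f,\chi^2f)=0$, and so
$$\|\nabla(\chi f)\|_2^2\lesssim H(\chi f,\chi f)=\tfrac12\sum_{\lambda,\rho}(D_\rho\chi)^2\,\nabla^2V(\rho)[f(\lambda+\rho),f(\lambda)]\lesssim r^{-2}\|\nabla u\|_2^2.\tag{3.2}$$
The Sobolev embedding into $L^{20}$ and Hölder's inequality now give
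$$\int_{B_{\theta r}}|\nabla h|^2\lesssim\theta^{9/5}\|\nabla u\|_2^2\qquad(1/r\le\theta\le1/2).$$

*Step 2: proof of (a).* Put $\Theta=\Theta(z,10r)$. Rotate $X$ so that the rotation given by rigidity in $L^2$ is $I$. It differs from the rotation given by rigidity in $L^4$ by $O(r^{-1/2}\|S\|_4)$. Since $|S|\lesssim\delta$, we obtain
$$\|\nabla u\|_2^2\lesssim\Theta,\qquad\|\nabla u\|_4^4\lesssim\|S\|_4^4\lesssim\delta^2\Theta.$$
After renaming radii, Step 1 gives
$$\Theta(z,\theta r)\le C(\theta^{9/5}+\delta^2)\Theta(z,r)+Cr^{-4},$$
with $C$ independent of $\theta$ and $\delta$. Choose $\theta$, and then $\delta$, so that the coefficient is at most $\theta^{3/2}$. Iteration proves (a).

*Step 3: proof of (b).* For $x\in B(z,200r)$, part (a) gives $\Theta(x,s)\lesssim s^{3/2}r^{-1/2}+s^{-4}$. Let $Q_s$ be the rotation given by rigidity for $\xi$ on $B(x,s)$. Then
$$|Q_r-I|\lesssim r^{-1/2},\qquad|Q_s-Q_{2s}|\lesssim\Theta(x,2s)^{1/2}/s,\qquad|\nabla\xi(x)-Q_s|\lesssim\Theta(x,s)^{1/2}.$$
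The last bound holds because $\nabla\xi$ is constant on triangles of unit size. Summing over dyadic $s$ between $r^{1/9}$ and $r$ gives $|G(x)|\lesssim r^{-1/6}$.

Now apply Step 1 with radius $20r$ and the given chart. By (3.1), $\|\nabla w\|_2\lesssim r^{-1/6}\sqrt m+r^{-2}$. By (3.2), the second differences of $h$ on $B_{19r}$ have norm $O(\sqrt m/r)$. Hence $\omega\lesssim r^{-1/6}(1+\sqrt m)$. Apply Lemma 3.1, and use $|W(S)-W(G)|\lesssim|G|^3$.

*Step 4: proof of (c).* After rescaling, $\nabla w$ tends to zero. The rescaled $\nabla h$ is precompact by (3.2) and Rellich's theorem. For a smooth test function $\zeta$ and $v=\zeta(\cdot/r)$, the computation of the quadratic term in Lemma 3.1 gives
$$0=H(h,v)=\int\mathbb C\nabla h:\nabla v+O(\sqrt m/r).$$
So the limit solves the stated equations. Since $\sup|G|\to0$, the rescaled $G$ and $\nabla u$ have the same limit. ∎

## 4. Cutting and pasting

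Put $A(z,r)=\{r<|x-z|<16r\}$. We say that $X$ has a **collar** at $(z,r)$ if it is crystalline in $A(z,r)$, has a Burgers vector $b$ there, and after a rotation satisfies $|G|\le\delta_1$ there. The *energy* of the collar is $m=\int_{A(z,r)}|G|^2$. Integration over circles gives
$$|b|^2\lesssim m,\qquad|b|\lesssim\delta_1r.$$
The constructions below increase $\sup|G|$ to at most $C(\delta_1+1/r)$, with $C$ absolute. We choose $\delta_1$ and $r_0$ so that this is much smaller than $\delta$.

Suppose $X$ and $Y$ have collars at $(0,r)$, both already rotated, with the same $b$. On $A=A(0,r)$, the difference $\xi_Y-\xi_X$ lifts to a single-valued $v:A\to\mathbb R^2$. Choose the lift so that its mean satisfies $|\bar v|\le1$. Let $\chi$ be a cutoff between $B_{5r}$ and $B_{6r}$.

To **insert $Y$ into $X$** is to form the configuration $X'$ which equals $Y$ in $B_{5r}$, equals $X$ outside $B_{6r}$, and in $A$ is the zero set of $\xi_X+\chi v$ modulo $\Lambda$.

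**Lemma 4.1.** The configuration $X'$ is crystalline in $A$. For every smooth matrix field $F$, with norms over $A$,
$$\|G_{X'}-F\|_2\lesssim\|G_X-F\|_2+\|G_Y-F\|_2+|\bar v|+r\|\nabla F\|_\infty.\tag{4.1}$$
With $\psi=\varphi_{4r}-\varphi_r$,
$$\Delta E(X',X)=E_Y(\varphi_r)-E_X(\varphi_r)+E_{X'}(\psi)-E_X(\psi)+O(1/r).\tag{4.2}$$
In particular,
$$\Delta E(X',X)=E_Y(\varphi_r)-E_X(\varphi_r)+O(m_X+m_Y+|\bar v|^2+1/r).\tag{4.3}$$

*Proof.* We have $|v|\lesssim1+\delta_1r$, so $|\nabla(\chi v)|\lesssim\delta_1+1/r$, and §2.2 applies. Estimate (4.1) follows from (2.2) and Poincaré's inequality for $v$. Here we use that $G_X$ and $G_Y$ are constant on triangles of unit size, so their local suprema are controlled by local $L^2$ norms.

For atoms in $B_{3r}$, $E_x(X')-E_x(Y)=O(r^{-3})$. For atoms outside $B_{8r}$, $E_x(X')-E_x(X)=O(r^2|x|^{-5})$. Summing gives (4.2). Finally, Lemma 3.1 and (4.1) with $F=0$ give (4.3). ∎

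The next lemma localizes (C), even when the Burgers vector is nonzero.

**Lemma 4.2.** If $X$ has a collar of energy $m$ at $(z,r)$, then
$$c_0e_X(B(z,r))\le E_X(\varphi_{z,r})+C(m+1/r).$$

*Proof.* Take $z=0$. If $b=0$, insert $X$ into the translate of $\Lambda$ for which $\bar v=0$. Then use (4.3) and Lemma 2.1(b).

If $b\ne0$, then $m\gtrsim1$. Fix $p$ with $|p|=100r$. The reflected configuration $p-X$ has chart $-\xi(p-\cdot)$. It has a collar at $(p,r)$ with Burgers vector $-b$.

Let $\chi$ be a cutoff between $B_{200r}$ and $B_{400r}$. Outside $B_{r/2}\cup B(p,r/2)$, consider the zero set of
$$x-\tfrac b{2\pi}\chi(x)\big(\arg x-\arg(x-p)\big)\pmod\Lambda.$$
Outside $B_{200r}$ we use the branch of the bracket that vanishes at infinity. This configuration is a modification of $\Lambda$, and it has $|G|\lesssim|b|/r$ away from its two holes. Insert $X$ at $0$ and $p-X$ at $p$, and call the result $Y$.

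Compute $\Delta E(Y,\Lambda)=\sum_xE_x(Y)$ using the partition of unity formed by $\varphi_r$, $\varphi_{p,r}$, $1-\varphi_{1000r}$ and the remainder. The first two parts each give $E_X(\varphi_r)+O(1/r)$. The third gives $O(1/r)$. The remainder gives $O(m)$, by Lemma 3.1 and (4.1). On the other hand, Lemma 2.1(b) gives $\Delta E(Y,\Lambda)\ge2c_0e_X(B_r)$. ∎

Let $\ell(b)$ be the least number of unit lattice vectors with sum $b$. After a rotation, $b=ia_1+ja_2$ with $i,j\ge0$ and $a_1\cdot a_2=\frac12$. Then $\ell(b)=i+j$ and $|b|^2=i^2+ij+j^2$. Hence, for $b\neq0$,
$$|b|^2\ge\ell(b),\quad\text{with equality only if }|b|=1.\tag{4.4}$$

**Lemma 4.3.** For $b\in\Lambda$ and $r\ge r(b)$, there is a configuration $Y$ with a collar at $(0,r)$ of Burgers vector $b$ and energy at most $C_b$, such that
$$E_Y(\varphi_r)\le K\ell(b)\log r+C_b.$$
Also, $Z\in\mathcal D$, and $E_Z(\varphi_r)-K\log r$ converges.

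*Proof.* For $b=0$ take $\Lambda$. Otherwise write $b=b_1+\dots+b_k$, with $k=\ell(b)$ and $|b_j|=1$. Put $p_j=\frac{(j-1)r}{2k}a_1$. Let $Y$ be the zero set of $x-\sum_ju_{b_j}(x-p_j)$ modulo $\Lambda$, outside the balls $B(p_j,r_0)$.

At distance $d$ from $\{p_j\}$, (2.2) gives $G=\sum_jG_{b_j}(\cdot-p_j)+O_b(d^{-2})$. On balls of radius comparable to $d$, the error in Lemma 3.1 is thus $O_b(1/d)$. This is summable over dyadic $d$. Each self-energy is $K\log r+O_b(1)$. Each cross term is bounded by
$$C\int_{B_{3r}}|x-p_i|^{-1}|x-p_j|^{-1}\,dx\le C_b.$$
For $b=a_1$ we have $Y=Z$, and the summability of the errors gives convergence. ∎

Call an atom a *strong defect* if $e_x>2\delta^2$. A $d_0$-separated $X$ is **almost minimal** in a ball $B$ if its modifications $X'$ in $B$ satisfy both of the following:

* $\Delta E(X',X)\ge-1$;
* $\Delta E(X',X)\ge0$ whenever every strong defect of $X'$ is a strong defect of $X$.

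Ground states are almost minimal in every ball. An almost minimal configuration is in equilibrium wherever it is crystalline in $B$, because small displacements there create no strong defect. Put
$$M(z,r)=e_X(\{r/2<|x-z|<32r\}).$$

**Lemma 4.4.** Let $X$ be almost minimal in $B(z,32r)$.

(a) If $X$ has a collar at $(z,r)$ with $b=0$, then $e_X(B(z,r))\lesssim m+1/r$. If $A(z,r)$ contains no atoms, then $e_X(B(z,r))\lesssim1/r$.

(b) If $X$ has a collar at $(z,r)$ and $r\ge r(b)$, then $E_X(\varphi_{z,r})\le K\ell(b)\log r+Cm+C_b$.

(c) If $z$ is a defect, then $M(z,r)\ge\eta$.

*Proof.* (a) In the first case, insert into $X$ the translate of $\Lambda$ for which $\bar v=0$. This creates no strong defect. So (4.3) gives $E_X(\varphi_{z,r})\le C(m+1/r)$, and Lemma 4.2 applies.

In the second case, delete $X_0=X\cap\overline{B(z,r)}$. This also creates no strong defect, so $E_{X_0}(1)\le C/r$. Now use (C).

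(b) Insert the configuration of Lemma 4.3, and use (4.3).

(c) Suppose $M(z,r)<\eta<\delta^2$. Then $\{2r/3<|x-z|<30r\}$ is empty of atoms or crystalline. In the second case, rigidity as in Lemma 2.2 gives $\int|G|^2\lesssim\eta$ there, after a rotation. Hence $|G|\lesssim\sqrt\eta$ on $A(z,r)$, and $|b|\lesssim\sqrt\eta$. For small $\eta$ this is a collar with $b=0$.

In both cases (a) gives $e_z\le C(\eta+1/r_0)<\delta^2$, which is a contradiction. ∎

## 5. There is only one core

Put $\kappa_0=2K/c_0$.

**Proposition 5.1.** For every $\kappa$ there is $R(\kappa)$ with the following property. Let $R\ge R(\kappa)$, and let $X$ be almost minimal in $B(z,R)$. Suppose that $z$ is a defect and that $e_X(B(z,R))\le\kappa\log R$. Then $X$ is crystalline in $\{R^{1/4}<|x-z|<R^{3/4}\}$, with a Burgers vector of length one, and
$$e_X(B(z,R^{1/2}))\le\kappa_0\log R^{1/2}.$$

*Proof.* Take any sequence $(X,R)$ satisfying the hypotheses, with $z=0$ and $R\to\infty$. It suffices to prove the conclusion along a subsequence. We suppress the index and pass to subsequences freely. In this proof, "bounded" and $O(\cdot)$ refer to the sequence.

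*Step 1: there are boundedly many clusters, and each has a nonzero Burgers vector.* Fix $\beta\in(0,\frac12]$. Choose a maximal $R^\beta$-separated family $x_1=0,x_2,\dots,x_J$ of defects in $B_{R/2}$. Summing Lemma 4.4(c) over disjoint annuli gives
$$e_X(B(x_i,R^\beta/2))\gtrsim\beta\log R.$$
Hence $J\lesssim\kappa/\beta$. We may assume that $J$ is constant and that the limits
$$d_{ij}=\lim\frac{\log|x_i-x_j|}{\log R}\in[\beta,1]\qquad(i\ne j)$$
exist. Put $d_{ii}=0$.

Call $t\in(\beta,1)$ a *regular level* if it differs from all the $d_{ij}$. The relation $d_{ij}<t$ is an equivalence relation. Its classes are the *clusters* at level $t$. We use only clusters whose members have $d_{1i}<1$.

Let $[t_1,t_2]$ be an interval of regular levels, with $t_1<t_2$, and let $x_i$ represent a cluster. The annulus
$$\{R^{t_1}<|x-x_i|<R^{t_2}\}\tag{5.1}$$
eventually contains no defect. The same is true for a slightly larger interval. Since $e_X(B_R)\le\kappa\log R$, the pigeonhole principle gives $r\in[R^{t_1},R^{t_2}]$ such that $M(x_i,r)$ is bounded for all the representatives at once.

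The annulus (5.1) is empty of atoms or crystalline. In the second case, Lemmas 2.2 and 3.2(b) give a collar of bounded energy at $(x_i,r)$. If the annulus were empty, or if its Burgers vector were zero, Lemma 4.4(a) would bound $e_X(B(x_i,r))$. This contradicts the logarithmic lower bound above. So (5.1) is crystalline, with a bounded, nonzero Burgers vector $b_i$.

*Step 2: upper bound.* Apply Step 1 with $\beta=\frac12$ and an interval of regular levels in $(\frac34,1)$. We obtain a collar of bounded energy at some $(0,T)$, with a constant Burgers vector $b\ne0$, and with $\log T/\log R\to\tau\in(\frac34,1)$. We may assume that
$$\sigma=\lim\frac{\log\big(2+\max\{|x|:x\in B_T\text{ is a defect}\}\big)}{\log R}$$
exists. Since $\tau$ is regular, $\sigma<\tau$. For the same reason there is $\varepsilon>0$ such that no defect has $T\le|x|\le R^{\tau+\varepsilon}$. Lemma 4.4(b) gives
$$E_X(\varphi_T)\le K\ell(b)\log T+O(1).\tag{5.2}$$

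*Step 3: lower bound.* Repeat Step 1 with a small $\beta$, and keep only the points $x_i\in B_T$. Choose an interval of regular levels in $(\beta,2\beta)$ and a corresponding radius $r$. Put
$$\psi=\varphi_T-\sum_i\varphi_{x_i,r},$$
where the sum contains one representative of each cluster at those levels. Then $0\le\psi\le1$. By Lemma 4.2, each $E_X(\varphi_{x_i,r})$ is bounded below.

The region $B_{16T}\setminus\bigcup_i\overline{B(x_i,r)}$ is connected and far from all defects, so it is crystalline. Split $\psi$ into $O(\log R)$ adapted functions with radii $\gtrsim r$. Apply Lemma 3.2(b) to each, after the rotation given by rigidity. The total error is $O(r^{-1/6}\log^2R)=o(1)$. Since $W(S)$ is invariant under rotations,
$$E_X(\varphi_T)\ge\int\psi W(S)-O(1).\tag{5.3}$$

Now take an interval $[t_1,t_2]\subset(2\beta,\tau)$ of regular levels and a cluster at these levels, represented by $x_i$. Put $\chi=\varphi_{x_i,R^{t_2}}-\varphi_{x_i,R^{t_1}}$. By Lemmas 2.2 and 3.2(b), after a single rotation we have $\int|G|^2=O(\log R)$ and $|G|=O(R^{-t_1/6})$ on the support of $\chi$. Hence (2.3) and (2.4) give
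$$\int\chi W(S)=\int\chi W(G)+o(1)\ge K|b_i|^2(t_2-t_1)\log R-O(\sqrt{\log R}).$$
For different clusters, and for disjoint intervals of levels, these cutoffs eventually have disjoint supports contained in $\{\psi=1\}$. Also $W\ge0$, and only finitely many levels are not regular. So (5.2) and (5.3) imply
$$\ell(b)\,\tau\ge\int_{2\beta}^\tau n(t)\,dt,\qquad n(t)=\sum_{\text{clusters at level }t}|b_i|^2.\tag{5.4}$$

*Step 4: conclusion.* For $t>\sigma$ there is one cluster, and $n(t)=|b|^2$.

For $t<\sigma$ there are at least two clusters, so $n(t)\ge2$. The monodromy around each cluster is a translation. Thus $G$ is single-valued on the disc with the clusters removed, and with this branch $\sum_ib_i=b$. By (4.4), $n(t)\ge\sum_i\ell(b_i)\ge\ell(b)$.

The quantities $b,\sigma,\tau$ were fixed before the small $\beta$ was chosen. Letting $\beta\to0$ in (5.4) gives
$$\big(|b|^2-\ell(b)\big)(\tau-\sigma)+\big(\max\{2,\ell(b)\}-\ell(b)\big)\sigma\le0.$$
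Both terms are nonnegative. The first forces $|b|=1$, and the second then forces $\sigma=0$. Since $\tau>\frac34$, this proves the first assertion.

Finally, Lemma 4.2, (5.2) and $\tau<1$ give $c_0e_X(B_T)\le K\log T+O(1)\le K\log R$ eventually. This proves the second assertion. ∎

**Corollary 5.2.** Put $R_*=R(\kappa_0)$. Under the hypotheses of Proposition 5.1, with $R\ge R_*^2$, the configuration is crystalline in $\{R_*<|x-z|<R^{3/4}\}$, with a Burgers vector of length one. Moreover,
$$e_X(B(z,s))\le2\kappa_0\log s\qquad(R_*\le s\le R^{1/2}).$$

*Proof.* Apply the proposition at radius $R$. Then apply it with $\kappa_0$ at the radii $R^{1/2},R^{1/4},\dots$, for as long as these are at least $R_*$. Consecutive annuli overlap. Every $s$ in the stated range has one of these radii in $[s,s^2]$. ∎

## 6. Proofs of the theorems

### Proof of Theorem 2

*Step 1: exterior estimates.* Let $X$ be an unbounded ground state with finitely many defects. It is crystalline outside some ball $B_{r_1}$. Take $r_1$ large. By Lemmas 2.1(d) and 2.2, the exterior has a Burgers vector $b$, and after a rotation
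$$\|G\|_{L^2(r_1<|x|<R)}\lesssim\sum_{j\ge0}2^{-j}e_X(B_{2^{j+3}R})^{1/2}.\tag{6.1}$$
The right side is $O(\sqrt R)$. So Lemma 3.2(b) gives $|G(x)|\lesssim|x|^{-1/6}$, and $X$ has a collar at $(0,R)$ for all large $R$. Lemmas 4.2 and 4.4(b) give
$$e_X(B_R)\le C\int_{A(0,R)}|G|^2+C_b\log R.\tag{6.2}$$

*Step 2: (1) implies (2).* This is trivial if $X$ is bounded. Otherwise, suppose that $e_X(B_R)/\log R\to\infty$. Since $e_X(B_R)\lesssim R$, we can choose $R_j\to\infty$ such that $m_j=e_X(B_{R_j})$ satisfies
$$e_X(B_{LR_j})\le2L^{3/2}m_j\qquad\text{for all }L\ge1.$$
Put $G_j=R_jm_j^{-1/2}G(R_j\,\cdot)$. By (6.1) and Lemma 3.2(c), a subsequence converges in $L^2_{\rm loc}(\mathbb R^2\setminus\{0\})$. The limit $G_\infty$ satisfies $\operatorname{curl}G_\infty=0$ and $\operatorname{div}\mathbb CG_\infty=0$ away from $0$, and
$$\int_{B_L}|G_\infty|^2\lesssim L^{3/2}\qquad(L\ge1).$$
Both equations extend across $0$, because a point has zero $H^1$-capacity. The interior estimate for the Lamé system gives $\sup_{B_{L/2}}|G_\infty|^2\lesssim L^{-1/2}$, so $G_\infty=0$. Dividing (6.2) at $R=R_j$ by $m_j$ now gives $1\le o(1)$, a contradiction.

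*Step 3: under (2), $X$ is a lattice or has one bounded core.* If $X$ has no defect, it is crystalline in the whole plane. Let $r\to\infty$ in Lemma 3.2(a), using $\Theta(0,r)\lesssim r$. This gives $\Theta(0,s)\lesssim s^{-4}$ for all large $s$. Hence $S=0$, and $X$ is a rigid image of $\Lambda$.

If $X$ has a defect, translate it to $0$. Apply Corollary 5.2 along a sequence $R\to\infty$ given by (2). Then $X$ is crystalline in $\{|x|>R_*\}$ with $|b|=1$, and $e_X(B_s)\le2\kappa_0\log s$ for all $s\ge R_*$.

*Step 4: the far field.* In the latter case Step 1 applies. A further rotation by a multiple of $\pi/3$ makes $b=a_1$. By (6.1),
$$\int_{r_1<|x|<R}|G|^2\lesssim\log R.$$
So there are radii $R_j\to\infty$ at which the collars have bounded energy. Summing Lemma 3.2(b) over dyadic scales gives, uniformly in $t>s$,
$$E_X(\varphi_t-\varphi_s)=\int(\varphi_t-\varphi_s)W(G)+O(s^{-1/6}\log s).\tag{6.3}$$
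Lemma 4.4(b) gives $E_X(\varphi_{R_j})\le K\log R_j+O(1)$. Combine this with (6.3), (2.3) and (2.4), for fixed $s$ and $t=R_j$. It follows that $W(G-G_b)$ is integrable near infinity.

Write $G-G_b=\nabla v$, so that $\operatorname{sym}\nabla v\in L^2$. Korn's inequality approximates $\nabla v$ by a skew matrix on each dyadic annulus. These matrices tend to zero, since $\nabla v\to0$ uniformly. The summation in Lemma 2.2 then gives $\nabla v\in L^2$. Thus $X\in\mathcal D$, and (2) implies (3). Clearly (3) implies (1). ∎

In Step 4 we now have $J_t\to0$. So (2.3) and (6.3) also show:
$$E_X(\varphi_R)-K\log R\ \text{ has a finite limit for every ground state }X\in\mathcal D.\tag{6.4}$$

### Proof of Theorem 1

For large $N$, consider the configurations that equal $Z$ outside $\overline{B_N}$. Each has a strong defect. Otherwise §2.2, with threshold $2\delta^2$, would give a single-valued chart on the whole plane, although $Z$ has Burgers vector $a_1$.

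Let $P(X)$ be the largest modulus of a strong defect of $X$. To keep the core away from the boundary, we minimize
$$\Delta E(X,Z)+\varepsilon_NP(X),\qquad\varepsilon_N=\tfrac12N^{-1/2}.$$
Suppose that the least distance in $X$ is below $d_0$. A closest pair contains an atom in $\overline{B_N}$, and this atom is a strong defect. Deleting it lowers the energy by at least $2$, as in Lemma 2.1(d), and raises $P$ by at most $3/2$. So we may restrict to $d_0$-separated configurations. These form a compact set on which the functional is lower semicontinuous. Let $X_N$ be a minimizer.

The configuration $X_N$ has a collar of bounded energy at $(0,2N)$. Comparing with $Z$, and using Lemmas 4.2 and 4.3, we get
$$c_0e_{X_N}(B_{2N})+\varepsilon_NP(X_N)\le K\log N+C.$$
Let $z_N$ be a strong defect of $X_N$. Then $|z_N|\lesssim\sqrt N\log N$, so $B(z_N,\sqrt N)\subset B_N$.

A modification $X'$ in $B(z_N,s)$, with $s\le\sqrt N$, raises $P$ by at most $s+2$. Hence
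$$\Delta E(X',X_N)\ge-\varepsilon_N(s+2)\ge-1.\tag{6.5}$$
A modification that creates no strong defect does not raise $P$. So $X_N$ is almost minimal in $B(z_N,\sqrt N)$. Corollary 5.2 gives
$$e_{X_N}(B(z_N,s))\le2\kappa_0\log s\qquad(R_*\le s\le N^{1/4}).$$

A subsequence of $X_N-z_N$ converges locally to a $d_0$-separated configuration $X$ containing $0$. By lower semicontinuity, $e_X(B_s)\le2\kappa_0\log s$ for all $s\ge R_*$. The limit is not a rigid image of $\Lambda$, since that would force $e_{z_N}\to0$.

Let $X'$ be a modification of $X$ in $B_s$. Enlarge $s$ so that no atom lies on $\partial B_s$. Replace the part of $X_N-z_N$ in $B_s$ by $X'\cap B_s$. By (2.1), the resulting energy differences converge to $\Delta E(X',X)$. By (6.5), this limit is nonnegative. So $X$ is a ground state. By Theorem 2, a rigid image of $X$ lies in $\mathcal D$. ∎

### Proof of Theorem 3

Let $X,Y\in\mathcal D$. Constants may now depend on $X$ and $Y$, and in particular on their least distances. On $A(0,R)$, both configurations satisfy $\|G-G_{a_1}\|_2\to0$ as $R\to\infty$. Consequently, in Lemma 3.1 the quantities $g$ and $\omega$ tend to zero, while $m$ stays bounded.

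Translate $Y$ by the vector $t=\bar v$ of §4, for which $|t|\le1$. The new mean mismatch is $o(1)$. The energy $E_Y(\varphi_R)$ changes by $O(1/R)$, by Lemma 3.1 applied to $R(\varphi_R(\cdot+t)-\varphi_R)$.

Insert $Y+t$ into $X$, and call the result $X^R$. By (4.1) with $F=G_{a_1}$, it also satisfies $\|G-G_{a_1}\|_{L^2(A(0,R))}\to0$. By Lemma 3.1, both terms containing $\psi$ in (4.2) equal $\int\psi W(G_{a_1})+o(1)$. Therefore
$$\Delta E(X^R,X)=E_Y(\varphi_R)-E_X(\varphi_R)+o(1).\tag{6.6}$$

If $X$ is a ground state, (6.4) and (6.6) give $\mathcal E(Y)\ge\mathcal E(X)$. Together with Theorem 1, this shows that $\gamma$ is finite and is attained at every ground state in $\mathcal D$.

Conversely, a modification $X'$ of $X\in\mathcal D$ lies in $\mathcal D$ and satisfies $\mathcal E(X')=\mathcal E(X)+\Delta E(X',X)$. So every minimizer of $\mathcal E$ is a ground state.

The same identity gives $\Delta E(X',Z)\ge\gamma-\mathcal E(Z)$ for every modification $X'$ of $Z$. For the matching upper bound, use (6.6) with $X=Z$, with $Y$ a ground state, and with $R=N/6$. Since $E_Z(\varphi_N)=K\log N+\mathcal E(Z)+o(1)$ by Lemma 4.3, the last assertion follows. ∎

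## 7. Potentials that satisfy (C)

The idea of transferring long-range interactions to short bonds is Theil's [T]. We include a proof of the form of the inequality that we need. Constants in this section are absolute.

**Proposition 7.1.** There is $q$ such that, for every sufficiently small $\alpha>0$, the following conditions imply (C).

1. $V(r)\ge\alpha^{-1}r^{-2}$ for $r\le1-\alpha$.
2. $V(1)=-1$, and $V(r)\ge-1+V'(1)(r-1)+(r-1)^2$ for $|r-1|\le\alpha$.
3. $|V^{(j)}(r)|\le\alpha r^{-q}$ for $r\ge1+\alpha$ and $j\le2$.
4. $\sum_\rho|\rho|V'(|\rho|)=0$.

*Proof.* Conditions 2–4 give $V'(1)=O(\alpha)$ and $E_*=-3+O(\alpha)$.

Suppose that the finite configuration $X$ has least distance $d<1-\alpha$. Deleting an atom of a closest pair lowers $E_X(1)$ by at least $(\alpha^{-1}-C)d^{-2}$. It lowers $e_X(\mathbb R^2)$ by at most $Cd^{-2}$. By induction on $\#X$, it suffices to prove (C), with some $c_0\le1$, for $(1-\alpha)$-separated $X$.

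*Short bonds.* A *bond* is a pair $\beta$ of atoms at distance $1+\epsilon_\beta\le1+\alpha$. Each atom lies in $n_x\le6$ bonds. Put
$$D_x=6-n_x+\sum_{\beta\ni x}\epsilon_\beta^2,\qquad D=\sum_xD_x.$$
We claim that
$$e_x\lesssim\sum_{|x'-x|\le2}D_{x'}.\tag{7.1}$$
This is clear if $n_x<6$. If $n_x=6$, the angle between consecutive bonded atoms $x_j,x_{j+1}$ is at least
$$\tfrac\pi3-C\big(|\epsilon_{xx_j}|+|\epsilon_{xx_{j+1}}|+(1-|x_j-x_{j+1}|)_+\big).$$
The last term is nonzero only if $x_jx_{j+1}$ is a bond. The six angles sum to $2\pi$, so the deviation of each from $\pi/3$ is controlled by the nearby bond strains. In particular, the hexagon is $O(\alpha)$-close to a regular one, and leaves no room for a further atom in $B(x,3/2)$. This proves (7.1).

Condition 2 gives
$$\sum_\beta V(1+\epsilon_\beta)+3\,\#X\ge V'(1)\sum_\beta\epsilon_\beta+\tfrac12D.\tag{7.2}$$

*Long range.* On $[1,\infty)$ write $V=\sum_{k\ge1}V_k$, using a smooth partition of unity with uniformly bounded derivatives, where $V_k$ is supported in $(k-1,k+1)$. Put
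$$f_k(x)=\tfrac12\sum_{|x'-x|>1+\alpha}V_k(x-x')-\tfrac12\sum_{|\rho|>1}V_k(\rho),\qquad s_k=\tfrac12\sum_{|\rho|>1}|\rho|V_k'(|\rho|).$$
Then $E_X(1)$ is the left side of (7.2) plus $\sum_{k,x}f_k(x)$. Below, the exponents $C$ do not depend on $q$.

Put $D^k_x=\sum_{|x'-x|\le100k}D_{x'}$. Call $x$ *$k$-good* if $D^k_x\le\eta_0k^{-2}$, where $\eta_0$ is small and absolute. There are $O(k^4D)$ other atoms, and each has $|f_k(x)|\lesssim\alpha k^{C-q}$.

If $x$ is $k$-good, then (7.1), §2.2 and rigidity give an inverse chart
$$y(\lambda)=x+Q(\lambda+u(\lambda))\ \text{ on }B_{20k},\qquad u(0)=0,\qquad|u|\lesssim k\sqrt{D_x^k}\ll1.$$
Every atom in this region has six bonds, so the bonds are exactly the images of the lattice bonds. For a lattice bond $\beta=\{\lambda,\lambda+a\}$, put $l_\beta(u)=a\cdot D_au(\lambda)$. Then $\epsilon_{y(\beta)}=l_\beta(u)+O(k^2D_x^k)$.

The linear part of $f_k(x)$ is
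$$\tfrac12\sum_{|\rho|>1}V_k'(|\rho|)\,\frac\rho{|\rho|}\cdot(u(\rho)-u(0)).$$
This form vanishes on infinitesimal rigid motions. By Korn's inequality on the lattice hexagon of side $4k$, it can be written as $\sum_\beta c_k(\beta)l_\beta(u)$. The sum runs over the bonds of the hexagon, and $|c_k(\beta)|\lesssim\alpha k^{C-q}$. By averaging, we may take $c_k$ invariant under the six lattice rotations. Taking $u=\mathrm{id}$ gives $\sum_\beta c_k(\beta)=s_k$. Taylor's theorem now yields
$$f_k(x)=\sum_\beta c_k(\beta)\,\epsilon_{y(\beta)}+O(\alpha k^{C-q}D_x^k).$$

Sum over the $k$-good atoms. Consider a bond of $X$ such that all atoms within distance $10k$ of it are $k$-good. It collects $c_k(\beta)$ exactly once for each bond $\beta$ of the hexagon in one of the three lattice directions. Its total coefficient is therefore $s_k/3$. There are $O(k^CD)$ other bonds. Hence
$$\sum_xf_k(x)=\frac{s_k}3\sum_\beta\epsilon_\beta+O(\alpha k^{C-q}D).$$
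Take $q=C+2$ and sum over $k$. Condition 4 gives $\sum_ks_k=-3V'(1)$, so the linear term cancels the one in (7.2). Thus $E_X(1)\ge(\frac12-C\alpha)D$, and (7.1) gives (C). ∎

**Proof of Proposition 4.** Put $\zeta(s)=\sum_\rho|\rho|^{-s}=6+O(3^{-s/2})$. A change of units turns the potential into $V=Ar^{-2p}-2Br^{-p}$, with any prescribed $A,B>0$. Choose them so that
$$A\zeta(2p)=B\zeta(p),\qquad A-2B=-1.$$
Then condition 4 holds, $V(1)=-1$, and $A,B=1+O(3^{-p/2})$.

Fix a small $\alpha$. Conditions 1, 3 and (V) clearly hold for large $p$. For condition 2, write
$$V=A(r^{-p}-1)^2+2(A-B)r^{-p}-A.$$
The first term has zero value and slope at $1$. For large $p$ it is at least $2(r-1)^2$ on $|r-1|\le\alpha$. On the same interval, the second term has second derivative $O(p^23^{-p/2}(1-\alpha)^{-p})=o(1)$. So condition 2 holds for large $p$. ∎
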